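# Scaling limits and universality: The nearest-neighbour Ising model on high-dimensional cylinders and slabs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a universality principle that identifies the scaling limit of a ferromagnet in its critical window as a $\Phi^4$ field in one or two dimensions. It has four inputs: (i) raising the inverse temperature acts like a mean-field interaction, (ii) this interaction averages on macroscopic scales, (iii) the barely subcritical susceptibilities have mean-field order, and (iv) barely subcritical correlations have negligible range.

We verify these inputs for the nearest-neighbour Ising model in every dimension $d\ge5$. On periodic slabs of thickness $L$ and side of order $L^{(d-2)/2}$, the magnetization field is asymptotically the $\Phi^4_2$ field. On cylinders it is asymptotically $\Phi^4_1$. We deduce that the correlation length of $\mathbb Z\times(\mathbb Z/L\mathbb Z)^{d-1}$ at the bulk critical point has order $L^{(d-1)/3}$, and that its profile across the window is the inverse spectral gap of the quartic oscillator. This confirms predictions of Brézin (1982) and of Brézin and Zinn-Justin (1985).

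## 1. Introduction

For $d\ge5$, scaling limits of the critical Ising model on $\mathbb Z^d$ are Gaussian [1, 14]. Physicists have long predicted that the interaction reappears when some directions are periodic. Suppose that $d-k$ directions have period $L$, and discard every mode that varies in those directions. What remains is a $k$-dimensional $\phi^4$ theory with coupling of order $L^{k-d}$. Its natural length is
$$\ell=L^{(d-k)/(4-k)},\tag{1.1}$$
which is much larger than $L$.

For $k=1$, Brézin [10] predicted that the critical correlation length of the cylinder has order $L^{(d-1)/3}$. This contradicts ordinary finite-size scaling, which would give order $L$. Brézin and Zinn-Justin [11] predicted that the quartic oscillator governs the whole critical window. For $k=2$, the same heuristic leads to the renormalized field $\Phi^4_2$. To our knowledge, none of these statements had been proved for the Ising model in any dimension.

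Earlier rigorous work uses one of two techniques.

(a) *A small parameter.* The $\Phi^4$ fields arise from Ising models whose interaction range diverges [25, 20, 17]. For weakly coupled $|\varphi|^4$ models on cubic tori, the renormalization group gives a non-Gaussian limit for the average field [19, 23].

(b) *Unwrapping.* Liu, Panis and Slade [18] compare the cubic torus with $\mathbb Z^d$. For the nearest-neighbour Ising model with $d\ge5$, they obtain the order of the two-point function at the subcritical edge of the window, and they show that the average spin is non-Gaussian there.

The nearest-neighbour model has no small parameter, and unwrapping loses its precision inside the window. Moreover, on cylinders and slabs the limit is a random field, and for $k=2$ it needs renormalization.

### 1.1. Main contributions of this paper

We adapt the strategy that Baslingker, Bhamidi, Broutin, Sen and Wang [6] developed for critical random graphs. They stop the model at a barely subcritical time, regard its components as blobs, and show that the blobs then merge in a mean-field way. A few susceptibilities of the blobs determine the limit. This strategy has been applied to percolation on the hypercube and the torus [7, 8].

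Theorem 3.4 is a counterpart for ferromagnets. An exponential tilt by $\int\phi^2$ replaces the multiplicative coalescent, and the blobs keep their spatial positions. We identify the limit by deriving its integration by parts formula from the second and fourth cumulants of the blobs. Theorems 4.1 and 4.2 apply this principle to the Ising model. The limits contain two non-universal constants. We bound them away from $0$ and $\infty$, but we do not prove that they converge as $L\to\infty$.

Several tools are borrowed.

- Lemma 5.1 is in the spirit of the skeleton inequalities of [12].
- The entropy argument in Section 5.5 goes back to [9].
- Lemma 6.1 extends a comparison in [18] to rectangular tori.
- Folded currents appear in [4], and Lemma 6.9 adapts the reflection argument of Duminil-Copin and Panis [13].
- Lemma 6.4 uses the source-switching idea behind the mixing theorem of Aizenman and Duminil-Copin [2]; see also [22].

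***Organization of the paper:*** Section 1.2 defines the models and Section 2 collects known facts. Sections 3 and 4 state the results, and Sections 5 and 6 prove them. Section 7 lists what remains open.

### 1.2. Models

Fix $d\ge5$, $k\in\{1,2\}$ and $R\ge1$. Let $L\to\infty$ through even integers, define $\ell$ by (1.1), and let $N$ be an even integer nearest to $R\ell$. Put
$$T=(\mathbb Z/N\mathbb Z)^k\times(\mathbb Z/L\mathbb Z)^{d-k},\qquad V=|T|\sim R^k\ell^4 .$$
We call the first $k$ directions *long* and the others *short*. For $x\in T$, let $\bar x=(R/N)(x_1,\dots,x_k)$, a point of $\mathbb T=(\mathbb R/R\mathbb Z)^k$.

A *ferromagnet* is a law on spins $\sigma_x=\pm1$ proportional to $\exp(\sum_{\{x,y\}}J_{xy}\sigma_x\sigma_y)$, with $J\ge0$. The *Ising model* has $J_{xy}=\beta$ for nearest neighbours and $J_{xy}=0$ otherwise. Its critical point on $\mathbb Z^d$ is $\beta_c$. The *magnetization field* is
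$$\phi_L(f)=\ell^{-3}\sum_{x\in T}f(\bar x)\sigma_x,$$
viewed as a random element of the Sobolev space $H^{-2}(\mathbb T)$.

## 2. Preliminaries

### 2.1. Notation

We write $\tau(x,y)=\langle\sigma_x\sigma_y\rangle$, $\tau(x)=\tau(0,x)$ and $\chi=\sum_x\tau(x)$. The fourth joint cumulant is $U_4$, and $\langle F;G\rangle$ is a covariance. For a list $Y$ of vertices, possibly with repetitions, $\sigma_Y$ is the product of the corresponding spins.

Put $\Lambda_r=[-r,r]^d\cap\mathbb Z^d$. Fourier transforms are unnormalized, so that $\hat\tau(0)=\chi$. Constants in $\lesssim$ and $\asymp$ never depend on $L$.

### 2.2. The limiting measures

For $D,\lambda>0$ and $a\in\mathbb R$, let $\gamma_D$ be the centred Gaussian measure with covariance $(1-D\Delta)^{-1}$ on $\mathbb T$. Define
$$\nu_{D,\lambda,a}(d\phi)\propto\exp\Big(-\lambda\int:\!\phi^4\!:+\big(a+\tfrac12\big)\int:\!\phi^2\!:\Big)\gamma_D(d\phi).$$
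For $k=2$ the colons denote Wick ordering with respect to $\gamma_D$, and this is the $\Phi^4_2$ measure [24]. For $k=1$ we use ordinary powers. Then $\nu_{D,\lambda,a}$ is the periodic Feynman–Kac measure of the operator
$$\mathsf H_{D,\lambda,a}=-\frac1{2D}\frac{d^2}{dy^2}+\lambda y^4-ay^2 .$$

### 2.3. Known results

We use Griffiths' inequalities freely. Every finite ferromagnet also satisfies the Gaussian inequality [21] and the tree bound [1]:
$$\langle\sigma_x\sigma_Y\rangle\le\sum_{a\in Y}\tau(x,a)\langle\sigma_{Y\setminus a}\rangle,\qquad 0\le-U_4(x_1,\dots,x_4)\le2\sum_z\prod_{i=1}^4\tau(x_i,z).\tag{2.1}$$
In particular, each moment is at most the corresponding sum over pairings.

For the Ising model on $T$ with $\beta\in[\beta_c/2,2\beta_c]$, the infrared bound [15] states that
$$0\le\hat\tau(p)\le C|p|^{-2}\qquad(p\ne0).\tag{2.2}$$
By the Aizenman–Graham inequality [5] and (2.1), for each $B$ there are $c,C,\chi_0>0$ such that
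$$c\chi^2\le\partial_\beta\chi\le C\chi^2\quad\text{whenever }\|\tau\|_2\le B\text{ and }\chi\ge\chi_0.\tag{2.3}$$

On $\mathbb Z^d$, the Gibbs state is unique for $\beta\le\beta_c$ [3]. Denote its two-point function and susceptibility by $\tau^{\mathbb Z}_\beta$ and $\chi^{\mathbb Z}$, and put $\tau_c=\tau^{\mathbb Z}_{\beta_c}$. By [13],
$$\tau_\beta^{\mathbb Z}(x)\lesssim(1+|x|)^{2-d}e^{-c|x|\sqrt{\beta_c-\beta}},\qquad\tau_c(x)\gtrsim(1+|x|)^{2-d}.\tag{2.4}$$
Finally, $(\beta_c-\beta)\chi^{\mathbb Z}\asymp1$ [1], and this product converges as $\beta\uparrow\beta_c$ [22].

### 2.4. Random currents

A current $n$ assigns a nonnegative integer to each edge and has weight $w(n)=\prod_eJ_e^{n_e}/n_e!$. It has *sources* $Y$ if its odd-degree vertices are those that occur an odd number of times in $Y$. Let $Z$ be the total weight of sourceless currents.

The measure $W^{Y,Y'}$ gives weight $w(n_1)w(n_2)/Z^2$ to each pair of currents with sources $Y$ and $Y'$. Its mass is $\langle\sigma_Y\rangle\langle\sigma_{Y'}\rangle$. Connections refer to $n_1+n_2$, and $\mathcal C(Y)$ is the union of the clusters of the entries of $Y$.

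The switching lemma [1, 3] says that, on an event determined by $n_1+n_2$ and contained in $\{x\leftrightarrow y\}$, appending $x,y$ to both source lists preserves the weight. It also holds when $n_2$ and the connection are confined to a subgraph.

A subscript $S$ means that the vertex set $S$ is deleted, with the convention that $\sigma_x=0$ on $S$. Put
$$\pi^Y(K)=W^{Y,\emptyset}[\mathcal C(Y)=K]=w^Y(K)(Z_K/Z)^2,$$
where $w^Y(K)$ depends only on the couplings inside $K$. Switching and conditioning on a cluster give the standard identities
$$\pi^{xy}(z\in K)=\tau(x,z)\tau(z,y),\tag{2.5}$$
$$\langle\sigma_u\sigma_v;\sigma_x\sigma_y\rangle=\sum_K\pi^{ux}(K)\tau_K(v,y)+\sum_K\pi^{vx}(K)\tau_K(u,y),\tag{2.6}$$
$$-\tfrac12U_4(x,a,b,c)=W^{xabc,\emptyset}[a,b,c\in\mathcal C(x)]=\sum_K\pi^{xa}(K)(\tau-\tau_K)(b,c).\tag{2.7}$$
More generally, $\langle\sigma_u\sigma_v;\sigma_Y\rangle=W^{uvY,\emptyset}[u\not\leftrightarrow v]$.

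By Griffiths' inequalities, $Z/Z_K$ is increasing in the couplings. Therefore:

**(M)** Lowering couplings that do not lie inside $K$ increases $\pi^Y(K)$.

Summing (M) over the sets $K$ disjoint from $S$, and then switching, gives
$$0\le(\tau-\tau_S)(x,y)\le\sum_{z\in S}\tau(x,z)\tau(z,y),\tag{2.8}$$
$$0\le\langle\sigma_Y\rangle-\langle\sigma_Y\rangle_S\le\sum_{z\in S}\sum_{a\in Y}\tau(z,a)\langle\sigma_z\sigma_{Y\setminus a}\rangle.\tag{2.9}$$

The next argument is from [2]. Conditioning on $\mathcal C(z)$ shows that
$$W^{xa,bc}[z\notin\mathcal C(x,b)]=W^{\emptyset,\emptyset}\big[\tau_{\mathcal C(z)}(x,a)\,\tau_{\mathcal C(z)}(b,c)\big].$$
Since $1-\alpha\alpha'\le(1-\alpha)+(1-\alpha')$ on $[0,1]^2$, it follows that
$$W^{xa,bc}[z\in\mathcal C(x,b)]\le\tau(x,z)\tau(z,a)\tau(b,c)+\tau(x,a)\tau(b,z)\tau(z,c).\tag{2.10}$$
One more switching gives
$$\pi^{xy}(z,w\in K)\le\tau(x,z)\tau(z,w)\tau(w,y)+\tau(x,w)\tau(w,z)\tau(z,y).\tag{2.11}$$

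We also need the Simon–Lieb inequality in the following form. For $J'\le J$,
$$\tau_J(x,z)\le\tau_{J'}(x,z)+\sum_{a,b}\tau_{J'}(x,a)(J-J')_{ab}\,\tau_J(b,z).\tag{2.12}$$
To prove it, regard $J'$ and $J-J'$ as parallel edges and take $n_2$ sourceless on $J'$. If the $J'$-cluster of $x$ misses $z$, it carries a unit of current on an edge $ab$ of $J-J'$. Remove that unit and switch $x,a$.

## 3. Results: Universality

Consider ferromagnets $\langle\cdot\rangle_s$ on $T$ that depend differentiably on $s\in[-s_L,0]$, where $s_L\to\infty$. We assume that they are invariant under translations, coordinate reflections and exchange of the long directions. The barely subcritical regime is $s\to-\infty$.

Let $\rho_\delta$ be the heat kernel on $\mathbb T$ at time $\delta$, and put
$$Q_\delta(\phi)=\iint\rho_\delta(x-y)\phi(x)\phi(y)\,dx\,dy .$$

**Condition 3.1.** There are $C_0,C_1$ such that, for each nonzero $p\in(2\pi/R)\mathbb Z^k$, each compact set of $s$, and all large $L$,
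$$\sum_yJ_{0y}\le C_0,\qquad C_0^{-1}\le(1+|s|)\frac{\chi}{\ell^2}\le C_0,\qquad\hat\tau\Big(\frac{Rp}N,0\Big)\le\frac{C_1\ell^2}{|p|^2}.$$

**Condition 3.2.** With suprema taken over any compact set of $s$:

(a) for every smooth $f\ge0$,
$$\lim_{\delta\to0}\limsup_L\sup_s\big|\partial_s\langle e^{\phi_L(f)}\rangle_s-\langle e^{\phi_L(f)};Q_\delta\rangle_s\big|=0;$$

(b) $\displaystyle\lim_{\delta,\delta'\to0}\limsup_L\sup_s\operatorname{Var}_s(Q_\delta-Q_{\delta'})=0$.

**Condition 3.3.** For every sufficiently negative $s$ and all large $L$,
$$-\sum_{a,b,c}U_4(0,a,b,c)\ge\chi^4/C_1,\qquad\sum_x|x_1|^4\tau(x)\le C_1\chi^3 .$$

**Theorem 3.4.** *Assume Conditions 3.1–3.3. Every sequence $L\to\infty$ has a subsequence along which the law of $\phi_L$ under $\langle\cdot\rangle_s$ converges to $\nu_{D,\lambda,a+s}$, locally uniformly in $s\le0$. All moments converge. The parameters satisfy*
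$$C_1^{-1}\le D\le C_1^{1/2},\qquad C_1^{-1}\le24\lambda\le2,$$
*and $|a|$ is bounded in terms of $C_0,C_1,R$.*

**Remark 1.** In the Fortuin–Kasteleyn representation, a tilt by $Q_\delta$ adds weak edges between all pairs of macroscopically close vertices. Condition 3.2 thus plays the role of the coalescence and averaging hypotheses of [6]. Condition 3.3 corresponds to their hypotheses on the third susceptibility and on the diameters of the blobs.

## 4. Results for the Ising model

**Theorem 4.1.** *Let $d\ge5$, $k\in\{1,2\}$ and $R\ge1$. There are constants $c_*,C>0$ depending only on $d$, sequences $D_L,\lambda_L\in[C^{-1},C]$, and a sequence $\beta_L$ with the following property. At inverse temperature $\beta_L+s/(c_*\ell^2)$, the Prokhorov distance between the law of $\phi_L$ and $\nu_{D_L,\lambda_L,s}$ tends to zero, locally uniformly in $s\in\mathbb R$.*

*For $k=1$ one may take $\beta_L=\beta_c$. For $k=2$ one has $|\beta_L-\beta_c|\lesssim L^{2-d}\log L$.*

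Next consider the infinite cylinder $\mathbb Z\times(\mathbb Z/L\mathbb Z)^{d-1}$. Its correlation length is defined by
$$\xi_L(\beta)^{-1}=-\lim_{j\to\infty}j^{-1}\log\sum_{x:\,x_1=j}\langle\sigma_0\sigma_x\rangle .$$
Let $\operatorname{gap}(s)$ be the difference between the two lowest eigenvalues of $-\frac12\frac{d^2}{dy^2}+y^4-sy^2$.

**Theorem 4.2.** *Let $d\ge5$. There are sequences $l_L\asymp L^{(d-1)/3}$ and $w_L\asymp L^{-2(d-1)/3}$ such that, for every $s\in\mathbb R$,*
$$\frac{\xi_L(\beta_c+sw_L)}{l_L}\longrightarrow\frac1{\operatorname{gap}(s)}$$
*as $L\to\infty$ through even integers. In particular, $\xi_L(\beta_c)\asymp L^{(d-1)/3}$.*

## 5. Proofs: Universality

Conditions 3.1–3.3 are in force in this section. Section 5.1 gives an expansion valid for the blobs. Sections 5.2 and 5.3 replace the critical model by blobs joined through weak edges. Sections 5.4 and 5.5 apply the expansion to that model and identify the limit.

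### 5.1. A second-order expansion

Treat spins as formal variables when differentiating. Write $\partial_a=\partial/\partial\sigma_a$ and $\mathcal D_z=\sum_a\tau(z,a)\partial_a$.

**Lemma 5.1.** *There is a translation-invariant kernel $r(x;z_1,\dots,z_5)\ge0$ with $\sum_{z_1,\dots,z_5}r\lesssim\chi^2$ such that, for every polynomial $G$ with nonnegative coefficients,*
$$\Big|\langle\sigma_xG\rangle-\langle\mathcal D_xG\rangle-\frac16\sum_{a,b,c}U_4(x,a,b,c)\langle\partial_a\partial_b\partial_cG\rangle\Big|\le\sum_{z_1,\dots,z_5}r(x;z)\langle\mathcal D_{z_1}\cdots\mathcal D_{z_5}G\rangle .$$

**Proof:** It suffices to take $G=\sigma_Y$ with $|Y|$ odd. We write $\mathcal R$ for any expression of the form on the right side.

Let $w_j$ be the $W^{xY,\emptyset}$-weight of the event that $\mathcal C(x)$ contains exactly $j$ entries of $Y$. Only odd $j$ occur. We have $\langle\sigma_xG\rangle=\sum_jw_j$, and switching gives $\langle\mathcal D_xG\rangle=\sum_jjw_j$. Put
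$$P=-\tfrac1{12}\sum_{a,b,c}U_4(x,a,b,c)\langle\partial_a\partial_b\partial_cG\rangle .$$
We will show that
$$w_3\ge P-\mathcal R,\qquad\sum_{j\ge3}jw_j\le3P+\mathcal R.\tag{5.1}$$
These bounds give $|\sum_j(j-1)w_j-2P|\le\mathcal R$, which is the lemma.

By (2.9) and (2.1), $\langle G'\rangle-\langle G'\rangle_K\le\sum_{z\in K}\langle\mathcal D_z^2G'\rangle$ for every monomial $G'$. Conditioning on $\mathcal C(x)$ therefore gives
$$\sum_{j\ge3}jw_j=\sum_{a,K}\pi^{xa}(K)\big(\langle\partial_aG\rangle-\langle\partial_aG\rangle_K\big)\le\sum_z\tau(x,z)\langle\mathcal D_z^3G\rangle.\tag{5.2}$$
In the same way, using (2.7) and switching,
$$P-w_3\le\sum_{a,b,c,z}W^{xa,bc}[b,z\in\mathcal C(x)]\,\langle\mathcal D_z^2\partial_a\partial_b\partial_cG\rangle .$$

By (2.5) and (2.8),
$$W^{xa,bc}[z\in\mathcal C(x),\,b\notin\mathcal C(x)]\ge\tau(x,z)\tau(z,a)\tau(b,c)-\sum_w\pi^{xa}(z,w\in K)\tau(b,w)\tau(w,c).$$
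Subtract this bound from (2.10), together with the bound obtained by exchanging the two pairs of sources. We get
$$W^{xa,bc}[b,z\in\mathcal C(x)]\le\sum_w\Big(\pi^{xa}(z,w\in K)\tau(b,w)\tau(w,c)+\pi^{bc}(z,w\in K)\tau(x,w)\tau(w,a)\Big).$$
By (2.11), the right side is at most a sum of trees. In each tree, two lines join $x,z,w$, and each of $a,b,c$ is attached to $z$ or $w$. This proves the first bound in (5.1).

For the second bound, let $G'$ be an even monomial, and write $\langle\sigma_u\sigma_v;G'\rangle$ as the weight of $\{u\not\leftrightarrow v\}$. Each of the clusters of $u$ and $v$ contains an odd number of entries of $G'$. If each contains one, condition on both clusters and use (2.6). If $\mathcal C(u)$ contains at least three, condition on $\mathcal C(v)$, apply (5.2) in its complement, sum over $\mathcal C(v)$, and apply (2.1) at $v$. The remaining case is symmetric. Hence
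$$\langle\sigma_u\sigma_v;G'\rangle\le\frac12\sum_{b,c}\langle\sigma_u\sigma_v;\sigma_b\sigma_c\rangle\langle\partial_b\partial_cG'\rangle+E_{uv}+E_{vu},$$
where $E_{uv}=\sum_z\tau(u,z)\langle\mathcal D_v\mathcal D_z^3G'\rangle$.

Now multiply the couplings touching $K$ by $t$ and integrate over $t\in[0,1]$. Griffiths' inequalities give
$$\langle G'\rangle-\langle G'\rangle_K\le\frac12\sum_{b,c}(\tau-\tau_K)(b,c)\langle\partial_b\partial_cG'\rangle+\sum_{u\in K}\sum_vJ_{uv}(E_{uv}+E_{vu}).$$
Here the terms with $b=c\in K$ account for the difference between isolating $K$ and deleting it. Insert this bound into the identity in (5.2). By (2.7), the first term contributes $3P$. By (2.5), the second contributes $\mathcal R$. ∎

### 5.2. The limiting flow

**Lemma 5.2.** *Along a subsequence, the laws of $\phi_L$ converge with all moments, locally uniformly in $s$, to measures $\mu_s$. There is a random variable $Q$ such that $\mu_s\propto e^{sQ}\mu_0$ and $Q_\delta-\mu_s(Q_\delta)\to Q-\mu_s(Q)$ in $L^2(\mu_s)$.*

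**Proof:** By Condition 3.1 and (2.1), the laws are tight and each $\phi_L(f)$ has uniformly Gaussian tails. Since $U_4\le0$,
$$\limsup_L\operatorname{Var}_s(Q_\delta)\lesssim\sum_p(1+|p|^2)^{-2}\lesssim1 .$$
By Condition 3.2(a), the Laplace transforms at nonnegative $f$ are equicontinuous in $s$. They determine the law, so a subsequence converges as stated.

By Condition 3.2(b), $Q_\delta-\mu_u(Q_\delta)$ converges in $L^2(\mu_u)$ to some $Q^u$, locally uniformly in $u$. Along one sufficiently fast sequence $\delta_j$, the convergence also holds $\mu_u$-almost surely for every $u$. Integrating Condition 3.2(a) gives
$$\mu_s-\mu_{s'}=\int_{s'}^sQ^u\mu_u\,du,\tag{5.3}$$
because both sides have the same Laplace transform.

Thus $s\mapsto\mu_s$ is locally Lipschitz in total variation. Nearby measures are not mutually singular, so $\mu_s(Q_{\delta_j})-\mu_{s'}(Q_{\delta_j})$ converges. Chebyshev's inequality shows that the limit is locally bounded. Consequently $Q=\lim_j(Q_{\delta_j}-\mu_0(Q_{\delta_j}))$ exists almost surely under every $\mu_u$, and $Q^u=Q-\mu_u(Q)$.

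On $\{|Q|\le n\}$, (5.3) is a linear equation with bounded coefficients. Solving it and letting $n\to\infty$ gives $\mu_s\propto e^{sQ}\mu_0$. ∎

### 5.3. Blobs joined by weak edges

Fix $m>0$ and let $s=-m/2$. The tilt of $\langle\cdot\rangle_s$ by $e^{tQ_\delta}$, with $t\ge0$, is again a ferromagnet.

**Lemma 5.3.** *For $0\le t\le m/2$, the tilted law of $\phi_L$ converges with all moments to $\mu_{s+t}$ as $L\to\infty$ and then $\delta\to0$. In this limit, its covariance convolved with $\rho_\delta$ stays bounded in $L^2(\mathbb T)$.*

**Proof:** Let $\tilde J(x,y)=\ell^{-6}\rho_\delta(\bar x-\bar y)$. Let $\tau_t$ be the tilted two-point matrix, and let $r_t\sim\chi_t/\ell^2$ be the row sum of $P_t=\tilde J\tau_t$. Since $U_4\le0$, we have $0\le\partial_tP_t\le2P_t^2$ entrywise. Hence
$$\partial_tr_t\le2r_t^2,\qquad\partial_t\|P_t\|_{HS}\le2r_t\|P_t\|_{HS},\qquad\operatorname{Var}_t(Q_\delta)\le2\|P_t\|_{HS}^2 .$$

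Suppose that convergence holds at $t_0$ and that $\|P_{t_0}\|_{HS}$ stays bounded. This is true for $t_0=0$. Then $r_{t_0}\le C_0+o(1)$, so $r_t$, $\|P_t\|_{HS}$ and the variance stay bounded for $t\le t_0+1/(4C_0)$.

The variance is the second derivative of the log-Laplace transform of the centred $Q_\delta$. So the tilting densities are uniformly integrable for $t\le t_0+1/(5C_0)$. Lemma 5.2 gives convergence in law for these $t$, as long as $t\le m/2$, and (2.1) gives convergence of moments. The step size is fixed, so finitely many steps suffice. ∎

### 5.4. Approximate integration by parts

Write $\mathbb E$ for expectation under $\mu_0$. Let $\Gamma$ and $\kappa$ be the covariances of $\mu_0$ and $\mu_{-m/2}$. By Condition 3.1,
$$\hat\Gamma(p)\lesssim(1+|p|^2)^{-1},\qquad\hat\kappa(p)\lesssim(m+|p|^2)^{-1}.$$
Lemma 5.3 and Griffiths' inequalities give $0\le\kappa\le\Gamma$. Since $k\le2$, the Hausdorff–Young inequality gives $\Gamma\in L^q$ for every $q<\infty$. For large $m$,
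$$\|\kappa\|_2^2\lesssim m^{-1},\qquad\sum_p\hat\kappa(p)^2\big(m+m^2\hat\Gamma(p)\big)\lesssim\log m,\qquad\int|x|^4\kappa(x)\,dx\lesssim m^{-3}.\tag{5.4}$$

Write the fourth cumulant of $\mu_{-m/2}$ at $(x,x+a,x+b,x+c)$ as $-m^{-4}\Theta_m(a,b,c)$. By the tree bound,
$$0\le\Theta_m(a,b,c)\le2m^4\int\kappa(z)\kappa(z-a)\kappa(z-b)\kappa(z-c)\,dz.\tag{5.5}$$
Thus $\Theta_m$ has bounded mass $g_m$ and concentrates at the origin as $m\to\infty$. Define
$$\Phi_m(f)=\int f(x)\Theta_m(a,b,c)\,\phi(x+a)\phi(x+b)\phi(x+c),$$
and let $:\!\Phi_m\!:(f)$ be its Wick ordering with respect to $\Gamma$.

Let $\mathcal P$ be the set of polynomials $F=\sum_n\int F_n\,\phi^{\otimes n}$ with kernels $F_n\in L^2$. By (2.1), the moment kernels of $\mu_0$ lie in $L^2$, so $F$ is defined in $L^2(\mu_0)$ by continuity. Put
$$\|F\|_*=\sum_n\max_{\mathfrak p}\int|F_n|\prod_{\{i,j\}\in\mathfrak p}\Gamma(x_i-x_j),$$
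where $\mathfrak p$ ranges over the partial pairings of $\{1,\dots,n\}$. By (5.4) and (5.5), $\Phi_m(f)\in\mathcal P$ and $\|\Phi_m(f)\|_*\lesssim\log m$.

From now on, $f$ belongs to the real orthonormal Fourier basis of $L^2(\mathbb T)$ and has frequency $p$. We write $\partial_f$ for the derivative in the direction $f$.

**Lemma 5.4.** *There is an even measure $\omega_m$ with $0\le\omega_m\lesssim(\log m)\,m^2\kappa*\kappa$ such that*
$$A_m(p)=m\big(1-m\hat\kappa(p)\big)+\hat\omega_m(p),\qquad B_m(f)=A_m(p)\phi(f)+\tfrac16:\!\Phi_m\!:(f)$$
*satisfy, for every $F\in\mathcal P$,*
$$\mathbb E[B_m(f)F]=m\hat\kappa(p)\,\mathbb E[\partial_fF]+O(m^{-1/3}\|F\|_*).\tag{5.6}$$
*The implicit constant depends on $F$ only through its degree.*

**Proof:** By density, we may assume that $F$ has smooth kernels. Apply Lemma 5.1 at $s=-m/2$, monomial by monomial, to $G=Fe^{mQ_\delta/2}$. Sum against $\ell^{-3}f(\bar x)$ and divide by $\langle e^{mQ_\delta/2}\rangle_s$. Then let $L\to\infty$ and $\delta\to0$, using Lemma 5.3. A derivative falling on the exponential produces a factor $m\rho_\delta*\phi$.

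*The first-order term* converges to
$$\hat\kappa(p)\,\mathbb E[\partial_fF+m\phi(f)F].$$

*The remainder* is $O(m^{-2})$ times an average over points $z_1,\dots,z_5$, each uniformly distributed on $\mathbb T$. At each point there is a derivative smoothed by $\kappa$. Bound the resulting moments by pairings. Three kinds of factor occur.

- A pair $z_i,z_j$ gives $m\,\kappa*\kappa+m^2\kappa*\Gamma*\kappa$, which is $O(\log m)$ by (5.4).
- A point $z_i$ paired with a variable of $F$ gives $\kappa+m\,\kappa*\Gamma$, which is bounded in $L^5$.
- Two variables of $F$ give $\Gamma$.

These factors are the limits of their versions at positive $\delta$, by Lemma 5.3 and the smoothness of $F$. Hölder's inequality in the $z_i$ bounds the remainder by $O(m^{-2}\log^2m\,\|F\|_*)$.

*The third-order term* has three parts.

1. If at least one derivative falls on $F$, use (5.5) and the same pairing bounds. The line from $x$ contributes $O(m^{-1})$, and the line to $F$ contributes $\|\kappa\|_2$. The total is $O(m^{-3/2}\log m\,\|F\|_*)$.

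2. Three factors $m\rho_\delta*\phi$ give $-(6m)^{-1}\mathbb E[\Phi_m(f)F]$. Here the limit $\delta\to0$ is justified because the moment kernels are bounded in $L^2$ and converge weakly.

3. One factor $m\rho_\delta*\phi$ and one contraction $m\rho_\delta(b-c)$ give $-m^{-1}\hat\omega'(p)\mathbb E[\phi(f)F]$. Here $\omega'$ is a weak limit point of $(2m)^{-1}\iint\Theta_m(\cdot,b,c)\rho_\delta(b-c)\,db\,dc$. By (5.4) and (5.5), $\omega'\lesssim m^2\kappa*\kappa$.

Multiply the resulting identity by $m$. Wick ordering adds $\frac12\iint\Theta_m(\cdot,b,c)\Gamma(b-c)\,db\,dc$ to $\omega'$. This defines $\omega_m$, and its bound follows from (5.4) and (5.5). ∎

### 5.5. Proof of Theorem 3.4

*The linear coefficient.* Take $F=\phi(f)$ in (5.6). This gives
$$A_m(p)\hat\Gamma(p)-\hat u_m(p)=m\hat\kappa(p)+o(1),\tag{5.7}$$
where $-6u_m(y)$ is the fourth cumulant of $\mu_0$ at $(a,b,c,y)$ integrated against $\Theta_m$. By the tree bound, $0\le u_m\lesssim\|\Gamma\|_4^4$.

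Since $\hat\Gamma(0)\ge C_0^{-1}$, the sequence $A_m(0)$ is bounded. Also $\hat\omega_m(0)\lesssim\log m$, so $m\hat\kappa(0)\to1$. The last bound in (5.4) then gives $m\hat\kappa(p)\to1$ and
$$A_m(p)-A_m(0)=D_m|p|^2+o(1),\qquad D_m=\tfrac12m^2\int x_1^2\,\kappa(x)\,dx .$$
Pass to a subsequence along which $A_m(p)\to A(p)=A_0+D|p|^2$, $g_m\to24\lambda$, and $u_m\to u$ weakly-$*$ in $L^\infty$. Condition 3.3 and (5.5) give $D\le C_1^{1/2}$ and $C_1^{-1}\le24\lambda\le2$.

*Exact integration by parts.* Because of the Wick ordering, $\mathbb E[\partial_fB_m(f)]=A_m(p)$. Taking $F=B_m(f)$ in (5.6) therefore gives $\mathbb E[B_m(f)^2]\to A(p)$. Along a further subsequence, $B_m(f)$ converges weakly in $L^2(\mu_0)$ to some $B(f)$, and
$$\mathbb E[B(f)F]=\mathbb E[\partial_fF]\qquad(F\in\mathcal P).\tag{5.8}$$
Taking $F=B_m(f)$ in (5.8) shows that $\mathbb E[B(f)^2]=A(p)$. So the convergence is strong. The Gaussian tails extend (5.8) to $F=e^{i\phi(h)}$, and hence to smooth compactly supported functions of finitely many coordinates.

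*Absolute continuity.* Since $\mathbb E[B(f)\phi(f)]=1$, the Cauchy–Schwarz inequality gives $A\hat\Gamma\ge1$. Thus $A_0\ge C_0^{-1}$ and $D\ge C_1^{-1}$.

By (5.7), $\hat u=A\hat\Gamma-1\ge0$. A bounded function with nonnegative Fourier coefficients has summable coefficients. Therefore
$$\sum_f\frac{\mathbb E\big[(B(f)-A(p)\phi(f))^2\big]}{A(p)}=\sum_p\big(A(p)\hat\Gamma(p)-1\big)\lesssim1.\tag{5.9}$$

Let $\gamma$ be the Gaussian measure with covariance $1/A$. By (5.8), each finite-dimensional marginal of $\mu_0$ has a density. By (5.9), its Fisher information relative to $\gamma$, in the Cameron–Martin norm, is bounded uniformly in the dimension. The Gaussian logarithmic Sobolev inequality [16] bounds relative entropy by half this information. Hence $\mu_0$ has a density $\psi$ with respect to $\gamma$.

*Identification.* By (5.9), $\Gamma$ differs from the covariance of $\gamma$ by a continuous function. That covariance lies in $L^3$, and $\Theta_m$ converges weakly to $24\lambda\delta_0$. Wick's formula now shows that, in $L^2(\gamma)$,
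$$\tfrac16:\!\Phi_m\!:(f)\longrightarrow\partial_f\mathcal V,\qquad\mathcal V=\lambda\int:\!\phi^4\!:_\gamma+\;c\int:\!\phi^2\!:_\gamma,$$
where $c$ is a constant controlled by (5.9). So $B(f)=A(p)\phi(f)+\partial_f\mathcal V$ holds $\mu_0$-almost surely.

On almost every line parallel to $f$, the function $\mathcal V$ is a polynomial, and (5.8) says that $\psi e^{\mathcal V}$ has derivative zero. Thus $\psi e^{\mathcal V}$ does not depend on any single coordinate. By Kolmogorov's zero-one law, it is constant.

Changing the reference mass from $A_0$ to $1$ gives $\mu_0=\nu_{D,\lambda,a}$, with $a$ bounded as claimed. Finally, $Q$ equals $\int:\!\phi^2\!:$ up to an additive constant. Lemma 5.2 then gives $\mu_s=\nu_{D,\lambda,a+s}$. ∎

## 6. Proofs: The Ising model

Section 6.1 locates the window and gives Condition 3.1. Sections 6.2–6.4 prove Condition 3.2, and Sections 6.5 and 6.6 prove Condition 3.3. The two theorems follow in Sections 6.7 and 6.8. We always assume $\beta\in[\beta_c/2,2\beta_c]$.

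### 6.1. Location of the critical window

Treating separately the momenta whose short components vanish, we find that for $P\ge1$,
$$V^{-1}\sum_{P/\ell<|p|<1/P}|p|^{-4}\lesssim P^{k-4}+P^{4-d}.\tag{6.1}$$
With (2.2), this gives
$$\|\tau\|_2^2\le C(d)(1+\chi^2/\ell^4).\tag{6.2}$$

Let $\mathbb L=(N\mathbb Z)^k\times(L\mathbb Z)^{d-k}$, and put $\eta=\max_{|x|\le1}\sum_{u\in\mathbb L\setminus0}\tau^{\mathbb Z}_\beta(x+u)$.

**Lemma 6.1.** *(a) Let $T'$ be obtained from $T$ by repeatedly doubling sides. For any nonnegative nearest-neighbour couplings on $T$, lifted to $T'$,*
$$\tau^T(x,y)\le\sum_{y'\text{ lift of }y}\tau^{T'}(x,y').$$

*(b) For $\beta<\beta_c$, we have $\tau(x)\le\sum_{u\in\mathbb L}\tau^{\mathbb Z}_\beta(x+u)$ and $0\le\chi^{\mathbb Z}-\chi\lesssim\eta(\chi^{\mathbb Z})^2$.*

**Proof:** For (a), it suffices to double one side. Let $\sigma,\sigma'$ be the spins on the two sheets, and put $\sigma^\pm=(\sigma\pm\sigma')/2$ and $B=\{x:\sigma^+_x\ne0\}$.

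First take two independent copies of $T$. The law of $B$ is proportional to the product of the partition functions of $B$ and $B^c$ at doubled couplings. By Griffiths' inequalities, this law satisfies the FKG lattice condition.

Passing to $T'$ reverses the sign of the $\sigma^-$ couplings on a seam. This multiplies the weight of $B$ by the probability that the free Fortuin–Kasteleyn model on $B^c$ has no cycle crossing the seam an odd number of times. That probability is increasing in $B$, and so is the conditional mean of $\sigma^+_x\sigma^+_y$. By the FKG inequality, $\langle\sigma_x^+\sigma_y^+\rangle$ increases. This is (a).

For (b), we work on $T'$ with the corresponding quantities $\chi'$ and $\eta'$, and let $T'$ grow at the end. This limit is justified because (2.4) and (2.12) give exponential decay uniformly over large tori.

By (2.11), the clusters $K$ that do not project injectively to $T$ have total mass at most $2\eta'\chi'^2$ under $\sum_x\pi^{0x}$. The current configurations on all other clusters project to distinct configurations on $T$, with the same internal weights.

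It remains to compare the factors $Z_K/Z$. We have
$$\log(Z/Z_K)=\beta\int_0^1\sum_{uv\text{ touching }K}\langle\sigma_u\sigma_v\rangle_t\,dt,$$
where the couplings touching $K$ are multiplied by $t$. By (a) and Griffiths' inequalities, each term on $T$ exceeds the corresponding term on $T'$ by at most $\eta'$. So projection multiplies the weight by at least $e^{-C\eta'|K|}$. Since $\sum_{x,K}\pi^{0x}(K)|K|=\chi'^2$, we obtain $\chi\ge\chi'-C\eta'\chi'^2$. ∎

At $\beta=\beta_c-m\ell^{-2}$, with $1\le m\le\log^2L$, summing (2.4) gives
$$\eta\lesssim\ell^{-2}m^{-1/2}\quad(k=1),\qquad\eta\lesssim\ell^{-2}\log L\quad(k=2).\tag{6.3}$$
Thus $\chi\asymp\chi^{\mathbb Z}$ if $m$ is a large constant when $k=1$, or a large multiple of $\log L$ when $k=2$.

For $j\ge1$, define $\beta^{(j)}_L$ by $\chi=j\ell^2$. By (2.3) and (6.2), $-\partial_\beta\chi^{-1}\asymp1$ as long as $\chi_0\le\chi\le j\ell^2$. Therefore, for each fixed $j$,
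$$|\beta_L^{(j)}-\beta_c|\lesssim\ell^{-2}(\log L)^{k-1},\qquad\beta^{(j)}_L-\beta^{(1)}_L\lesssim\ell^{-2},\qquad\chi\big(\beta_L^{(j)}-m\ell^{-2}\big)\asymp\frac{\ell^2}{1+m}.\tag{6.4}$$
The last estimate holds for bounded $m\ge0$ and large $L$, with constants independent of $m$.

We call a sequence of inverse temperatures *admissible* if it tends to $\beta_c$ and has $\chi=O(\ell^2)$.

### 6.2. Folded currents

Let $\theta$ be a reflection $x_i\mapsto j-x_i$. If its fixed planes cut edges, insert a spin at the midpoint of each such edge, joined to both ends with coupling $\beta'$, where $\tanh^2\beta'=\tanh\beta$. The law of the original spins is unchanged. The fixed vertices form the *mirror*, which separates two halves $\mathbb H$ and $\theta\mathbb H$.

Folding a single current along the mirror produces a pair of currents on one half. Let $\Omega$ be the set of vertices of $\mathbb H$ that their sum does not connect to the mirror. Given $\Omega$, the two currents on $\Omega$ are independent currents of the Ising model on the induced graph. We denote the two-point function of that model by $\tau^\Omega$. We write $\mathbf E$ for the average over $\Omega$ under the sourceless current.

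Switching along a path from $v\in\mathbb H$ to the mirror moves a source from $v$ to $\theta v$. So the only currents that contribute to $\langle(\sigma_v-\sigma_{\theta v})\sigma_Y\rangle$ are those whose folded cluster of $v$ avoids the mirror.

For $z\in\mathbb H$ and $K\subseteq\mathbb H$, let $\tilde\pi^{vz}(K)$ be the normalized weight of the currents with sources $v,z$ whose folded cluster of $v$ is $K$. Then
$$\tau^\theta(v,z):=\tau(v,z)-\tau(\theta v,z)=\sum_K\tilde\pi^{vz}(K)=\mathbf E\,\tau^\Omega(v,z)\ge0.\tag{6.5}$$
This recovers the Messager–Miracle-Solé inequality: $\tau(x)$ is nonincreasing in each $|x_i|$.

Write $x^*$ for the folded image of $x$, and put $\nabla(z)=|\tau(v,z)-\tau(\theta v,z)|$.

**Lemma 6.2.** *For $v\in\mathbb H$, $u\notin\theta\mathbb H$ and $a,b\in T$,*
$$|\langle\sigma_u(\sigma_v-\sigma_{\theta v});\sigma_a\sigma_b\rangle|\le\nabla(a)\tau(u,b)+\nabla(b)\tau(u,a)+3\sum_{z\in\mathbb H}\nabla(z)\tau(u,z)\tau(a^*,z)\tau(b^*,z).$$

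**Proof:** Expand $\langle(\sigma_v-\sigma_{\theta v})\sigma_u\sigma_a\sigma_b\rangle$ according to the folded cluster $K$ of $v$. This cluster contains one or three of the entries $u,a^*,b^*$.

If it contains only $a^*$, the contribution is at most $\nabla(a)\tau(u,b)$ in absolute value. The case of $b^*$ is symmetric.

If it contains all three, condition on $\Omega$ and use (2.7) and the tree bound inside $\Omega$. By (6.5), this gives one copy of the last sum in the statement.

If it contains only $u$, the contribution is $\sum_K\tilde\pi^{vu}(K)\tau_{K\cup\theta K}(a,b)$. From this we must subtract $\sum_K\tilde\pi^{vu}(K)\tau(a,b)$. Now
$$\tilde\pi^{vu}(z\in K)=\mathbf E[\tau^\Omega(v,z)\tau^\Omega(z,u)]\le\nabla(z)\tau(u,z).$$
So (2.8) and (6.5) bound the difference by two further copies of the last sum. ∎

### 6.3. Macroscopic averaging

For a probability measure $\rho$ on $T$, put
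$$X_\rho=\ell^{-2}\sum_{x,y}\rho(y)\sigma_x\sigma_{x+y}.$$
Let $X_r$ correspond to the uniform measure on $\Lambda_r$. Up to a factor $1+o(1)$, the variable $Q_\delta$ is also of this form, with $\rho$ a product measure.

**Lemma 6.3.** *Along every admissible sequence,*
$$\lim_{r\to\infty,\ \delta\to0}\limsup_L\operatorname{Var}(X_r-Q_\delta)=0 .$$
*The convergence is uniform over sequences with a common bound on $\chi/\ell^2$.*

**Proof:** Sample $v_0$ and $v_d$ independently from the two product measures. Pass from one to the other by changing one coordinate at a time, obtaining $v_0,\dots,v_d$. Let $\rho_i$ be the law of $v_i$, and put
$$F_i(z)=\mathbb E\,|\tau(v_i,z)-\tau(v_{i-1},z)| .$$
Apply Lemma 6.2 with $u=0$ and $b=a+y$, and sum over $a$. The Cauchy–Schwarz inequality and (6.2) give
$$\operatorname{Var}(X_r-Q_\delta)\lesssim\sum_i\|F_i\|_2+o(1).$$

Since $\tau$ is monotone in $|x_i|$, the norm $\|\tau(\cdot+e_i)-\tau\|_1$ is twice the oscillation of the sums of $\tau$ over hyperplanes normal to $e_i$. By (2.2), this is $O(\ell)$. Hence $\|F_i\|_1\lesssim(\sqrt\delta+o(1))\ell^2$.

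Also $F_i\le(\rho_i+\rho_{i-1})*\tau$. Split this last function at frequency $P/\ell$. The low-frequency part is at most $C_P\ell^{-2}$ pointwise. By (6.1), the high-frequency part has squared $\ell^2$ norm at most $C(P^{k-4}+P^{4-d}+P^4r^{-d})$. Therefore
$$\limsup_L\|F_i\|_2^2\lesssim C_P\sqrt\delta+\big(P^{k-4}+P^{4-d}+P^4r^{-d}\big)^{1/2}.$$
Let $\delta\to0$ and $r\to\infty$, and then let $P\to\infty$. ∎

### 6.4. Mean-field merging

Fix an admissible sequence and an external field $0\le h_x\le C'\ell^{-3}$. Represent the field by edges to a ghost vertex $\mathfrak g$.

Let $\bar\tau$ be the two-point function in the constant field $C'\ell^{-3}$. By (2.1), $\sum_{x\in T}\bar\tau(0,x)\lesssim\ell^2$ and $\bar\tau(0,\mathfrak g)\lesssim\ell^{-1}$. Since the critical Gibbs state is unique, local expectations converge to their critical values, uniformly in what is deleted far away.

A *target* is either the function $b=\ell\,\mathbf 1_{\mathfrak g}$ or a function $0\le b\le C'\ell^{-2}$ on $T$. Put
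$$\psi^b_S(y)=\sum_xb(x)\tau_S(y,x).$$
Then $\psi^b_S\lesssim1$. By (2.8), for $S'\subseteq T$,
$$0\le\psi_S^b(y)-\psi^b_{S\cup S'}(y)\lesssim\sum_{z\in S'}\bar\tau(y,z).\tag{6.6}$$
We call $S=S_L\subseteq T\cup\{\mathfrak g\}$ *far* if $\operatorname{dist}(0,S\cap T)\to\infty$.

**Lemma 6.4.** *For $v\in\mathbb Z^d$ and finite $A\subset\mathbb Z^d$, there is a number $e(v,A)\in[0,1]$, depending only on $d$, $v$ and $A$, such that for all targets and all far $S$,*
$$\psi^b_{S\cup A}(v)-e(v,A)\,\psi_S^b(0)\longrightarrow0 .$$
*Moreover, $1-e(v,A)\le\sum_{z\in A}\tau_c(v,z)$.*

**Proof:** If $v\in A$, take $e(v,A)=0$. Assume from now on that $v\notin A$.

*Choice of weights.* Let $a_r(y)$ be proportional to $\prod_i(1-|y_i|/r)_+$, normalized so that $\zeta_r=a_r\tau_c$ is a probability measure. The function $a_r*\tau_c$ is positive definite, so it is at most its value $1$ at the origin. It also vanishes at infinity. By monotonicity and (2.4),
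$$\|\zeta_r(\cdot+e_i)-\zeta_r\|_1=2\zeta_r\{y_i=0\}\lesssim1/r .$$

Given $n$, choose $n\le r_1<\dots<r_n$ so that $\sum_y\zeta_{r_j}(y)(a_{r_i}*\tau_c)(y)\le1/n$ whenever $i<j$. Let $a=n^{-1}\sum_ia_{r_i}$ and $\zeta=a\tau_c$. Then
$$2\sum_y\zeta(y)(a*\tau_c)(y)\le1+2/n,\qquad\|\zeta(\cdot+e_i)-\zeta\|_1\lesssim1/n.\tag{6.7}$$

*Concentration.* Put $\mathcal N=\sum_ya(y-v)\mathbf 1[y\in\mathcal C(v)]$ and $\mathbf W=\sum_xb(x)W_{S\cup A}^{vx,\emptyset}$. Let $\overline{\mathbf W}$ be the same measure with no deletions, with the constant field, and with the largest target of the same type. By translation invariance, (2.5), (2.11) and (6.7),
$$\limsup_L\overline{\mathbf W}[(\mathcal N-1)^2]\lesssim1/n .$$

We transfer this bound to $\mathbf W$. Take a large box $\Lambda$, and replace the connections in $\mathcal N$ by connections inside $\Lambda$. After switching $v,y$, a connection that is lost forces the current with sources $v,y$ to reach $\partial\Lambda$ or $\mathfrak g$. By (2.5), the $L^1$ error under either measure is at most
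$$C\sum_ya(y-v)\sum_{z\in\partial\Lambda}\tau_c(v,z)\tau_c(z,y)+o(1).$$
By (2.4), this vanishes as $\Lambda\uparrow\mathbb Z^d$.

The weight of a given pair $(n_1,n_2)$ on the edges of $\Lambda$, with source sets $\partial n_1$ and $\partial n_2$, is
$$w(n_1)w(n_2)\,(Z'/Z)^2\sum_xb(x)\langle\sigma_v\sigma_x\sigma_{\partial n_1}\rangle'\langle\sigma_{\partial n_2}\rangle' .$$
Here a prime means that the edges of $\Lambda$ are removed. The two correlations are smaller for $\mathbf W$ than for $\overline{\mathbf W}$. The ratio $Z'/Z$ is a local expectation, and its limits for the two measures differ by a factor at most $e^{C|A|}$.

So on $\Lambda$ we have $\mathbf W\le C_A\overline{\mathbf W}$ for large $L$, with $C_A$ independent of $\Lambda$. It follows that $\limsup_L\mathbf W[|\mathcal N-1|]\le C_An^{-1/2}$.

*Conclusion.* Pass to a subsequence along which $\psi^b_S\to F$ and $\psi^b_{S\cup A}\to F_A$ pointwise. Computing $\mathbf W[\mathcal N]$ by (2.5) gives
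$$\Big|F_A(v)-\sum_ya(y-v)\tau_{c,A}(v,y)F_A(y)\Big|\le C_An^{-1/2},\tag{6.8}$$
where $\tau_{c,A}$ is the critical two-point function with $A$ deleted.

For $A=\emptyset$, (6.8) says that $\|F-\zeta*F\|_\infty\lesssim n^{-1/2}$. By (6.7), the bounded function $F$ is constant. For general $A$, (6.6) shows that $F_A(y)\to F(0)$ as $y\to\infty$. Also $\zeta$ escapes to infinity as $n\to\infty$. So (6.8) proves the convergence, with $e(v,A)$ any fixed limit point of $\sum_ya(y-v)\tau_{c,A}(v,y)$. The bound on $1-e(v,A)$ follows from (2.8) and $a*\tau_c\le1$. ∎

Now let $b$ be a target on $T$, and write $\psi^{\mathfrak g}$ for the ghost target. Define
$$\Pi_u(K)=\sum_xb(x)\pi^{ux}(K),\qquad\Pi'_v(K)=\ell\,\pi^{v\mathfrak g}(K),$$
$$I(u,v)=\sum_K\Pi_u(K)\psi^{\mathfrak g}_K(v)=\sum_K\Pi'_v(K)\psi^b_K(u).$$
The two expressions for $I$ agree because both give the weight of two disjoint clusters. The measures $\Pi_u$ and $\Pi'_u$ have bounded mass, and both give mass $O(\bar\tau(u,z))$ to the event $\{z\in K\}$.

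**Lemma 6.5.** *There are numbers $\alpha(u,v)\in[0,1]$, depending only on $d$, $u$ and $v$, with $\alpha(u,v)\to1$ as $|u-v|\to\infty$, such that every subsequential pointwise limit of $I$ is a constant multiple of $\alpha$.*

**Proof:** Choose $r_L\to\infty$ so slowly that $\bar\tau(y,\cdot)-\tau_c(y,\cdot)\to0$ in $\ell^2(\Lambda_{r_L})$ for every $y$. Put $K_r=K\cap\Lambda_r$ and $K^\infty=K\setminus\Lambda_{r_L}$. We write $\approx$ for equality up to an error that vanishes when $L\to\infty$, then $y\to\infty$, and then $r\to\infty$.

By (6.6), replacing $K$ by $K_r\cup K^\infty$ in the first formula for $I$ costs $O(\sum_{z\notin\Lambda_r}\tau_c(u,z)\tau_c(v,z))+o(1)$. This is negligible because $\tau_c\in\ell^2$. Lemma 6.4 and another use of (6.6) give
$$I(u,v)\approx\sum_K\Pi_u(K)e(v,K_r)\psi^{\mathfrak g}_{K^\infty}(y)\approx\sum_K\Pi_u(K)e(v,K_r)\psi^{\mathfrak g}_K(y).$$

Write $e(v,K_r)=\sum_{A\subseteq\Lambda_r}c_A\mathbf 1[K\cap A=\emptyset]$, and condition instead on the cluster of $y$. The last sum becomes $\sum_Ac_A\sum_K\Pi'_y(K)\,\Xi_K(A)$, where
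$$\Xi_S(A)=\sum_xb(x)W_S^{ux,\emptyset}[u\notin\mathcal C(A)]=W_S^{\emptyset,\emptyset}\big[\psi^b_{S\cup\mathcal C(A)}(u)\big].$$

Deleting more vertices increases the weight of every cluster that avoids them, by (M), and it decreases the total mass. So
$$|\Xi_K(A)-\Xi_{K^\infty}(A)|\lesssim\sum_{z\in K\cap\Lambda_{r_L}}\bar\tau(u,z).$$
The $\Pi'_y$-integral of the right side is $O((\tau_c*\tau_c)(u-y))+o(1)$, which is negligible.

For far $S$, the law of $\mathcal C(A)$ under $W_S^{\emptyset,\emptyset}$ is tight on the finite subsets of $\mathbb Z^d$. Indeed, $W_S^{\emptyset,\emptyset}[w\leftrightarrow z]=\tau_S(w,z)^2$, and we may sum this over the boundary of a large box and over $z=\mathfrak g$. The law has a limit depending only on $d$ and $A$, because each $Z_K/Z$ is a local expectation. Lemma 6.4 therefore gives
$$\Xi_S(A)=x(u,A)\,\psi_S^b(0)+o(1),$$
with $x(u,A)$ depending only on $d$, $u$ and $A$.

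Using (6.6) once more, we obtain $I(u,v)\approx\alpha_r(u,v)I(0,y)$, where $\alpha_r(u,v)=\sum_Ac_Ax(u,A)$.

To bound $\alpha_r$, take $\beta=\beta_L^{(1)}$, $h=0$, $b=\ell^{-2}$ and $S=\emptyset$. Then $\Pi_u$ is a probability measure, and $\alpha_r(u,v)=\lim_L\Pi_u[e(v,K_r)]$. Hence
$$1-(\tau_c*\tau_c)(u-v)\le\alpha_r(u,v),\qquad0\le\alpha_r(u,v)\le1.$$
Let $\alpha$ be a pointwise limit point of $\alpha_r$. ∎

Let $H=\sum_{x\sim y}\sigma_x\sigma_y$, the sum being over edges, and put $c_*=\frac12\sum_{i=1}^d(\alpha(0,e_i)+\alpha(e_i,0))$.

**Proposition 6.6.** *We have $c_*>0$. For each $j$, the Ising models at $\beta=\beta^{(j)}_L+s/(c_*\ell^2)$, $s\le0$, satisfy Condition 3.2.*

**Proof:** Fix a smooth $f\ge0$. Take $h_x=t\ell^{-3}f(\bar x)$ with $t\in[0,1]$, and $b(x)=\ell^{-2}f(\bar x)$. By (2.6),
$$\partial_t\langle\sigma_u\sigma_v\rangle=\ell^{-2}\big(I(u,v)+I(v,u)\big).$$
Lemma 6.5 holds along arbitrary sequences, so it holds uniformly in $t$ and in the choice of origin. Sum over the $V\asymp\ell^4$ origins and integrate in $t$. This gives
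$$\lim_{r\to\infty}\limsup_L\big|\langle\ell^{-2}H-c_*X_r;\,e^{\phi_L(f)}\rangle\big|=0,$$
uniformly over admissible sequences with a common bound on $\chi/\ell^2$.

If $c_*$ were zero, then by (6.4) the variable $\phi_L(1)$ would have the same limiting Laplace transforms at $\beta_L^{(1)}$ and $\beta_L^{(2)}$. This is impossible, since the variances differ by a factor of two. So $c_*>0$, and Lemma 6.3 now gives both parts of Condition 3.2. ∎

### 6.5. The fourth cumulant

In this section and the next, constants depend only on $d$.

**Lemma 6.7.** *If $\chi_0\le\chi\le\ell^2$, then $-\sum_{a,b,c}U_4(0,a,b,c)\gtrsim\chi^4$.*

**Proof:** Let $M=\sum_x\sigma_x$. By (2.7), the left side equals
$$2\sum_{a,K}\pi^{0a}(K)\big(\langle M^2\rangle-\langle M^2\rangle_K\big).$$
By (2.3), there is a direction $i$ such that $\langle M^2;\sigma_z\sigma_{z+e_i}\rangle\ge c\chi^2$. By (2.6), (M) and (2.8), deleting the edges $\{z',z'+e_i\}$ for $z'\in S$ lowers this covariance by at most $C\chi^2\sum_{z'\in S}\tau(z,z')$. Further, deleting one edge $uv$ lowers $\langle M^2\rangle$ by
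$$\frac{\tanh\beta\,\langle M^2;\sigma_u\sigma_v\rangle}{1-\tanh\beta\,\langle\sigma_u\sigma_v\rangle}\ \ge\ \tanh\beta\,\langle M^2;\sigma_u\sigma_v\rangle .$$

Select each $z\in K$ independently with probability $\varepsilon$, and delete the selected edges $\{z,z+e_i\}$ one at a time. Averaging over the selection gives
$$\langle M^2\rangle-\langle M^2\rangle_K\ge\chi^2\Big(c\varepsilon|K|-C\varepsilon^2\sum_{z,z'\in K}\tau(z,z')\Big).$$
By (2.5) and (2.11), the sum of this against $\pi^{0a}(K)$ is at least $\chi^4(c\varepsilon-2C\varepsilon^2\|\tau\|_2^2)$. Use (6.2) and take $\varepsilon$ small. ∎

### 6.6. The range of correlations

Put $t(j)=\sum_{x:\,x_1=j}\tau(x)$. Let $\tau^\circ(j)$ be the average of $\tau(je_1+y)$ over all $y$ in the short directions. In this section we assume $\beta\le\beta_c+L^{-2}$. By (6.4), this covers the critical window.

**Lemma 6.8.** *For $0\le j\le N/4$,*
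$$\tau(2je_1)\lesssim(1+j)^{-5/2}+L^{2-d}+\tau^\circ(j).$$

**Proof:** We may assume that $j$ is large. Put $\varepsilon=\min(j^{0.9},L)^{-2}$, and let $\tau'$ be the two-point function on $T$ at $\beta_c-\varepsilon$. Let $q$ be $2\varepsilon\tau'$ convolved with the adjacency kernel. By (2.12), $\tau\le\tau'+q*\tau$, and therefore
$$\tau\le\sum_{i<d}q^{*i}*\tau'+q^{*d}*\tau .$$

By Lemma 6.1(b) and (2.4), $q$ has bounded mass, and its mass beyond distance $cj$ is $O(e^{-c'j^{0.1}})$. So the first sum, evaluated at $2je_1$, is $O(j^{-5/2})$.

In the last term, split $\tau$ into its average over the short directions and the rest. By monotonicity, the average contributes $O(\tau^\circ(j)+j^{-5/2})$. By (2.2), the rest contributes at most
$$C\int\min(1,\varepsilon|p|^{-2})^d\,|p|^{-2}\,dp\lesssim\varepsilon^{(d-2)/2}\lesssim j^{-5/2}+L^{2-d}.\qquad∎$$

For a set $\Omega\ni0$, put
$$\varphi(\Omega)=\beta\sum_{a\in\Omega,\ b\notin\Omega,\ a\sim b}\tau^\Omega(0,a).$$
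For the mirror $\{x_1=n\}\cup\{x_1=n-N/2\}$, let $r_n(i)$ be the distance from the plane $\{x_1=i\}$ to the mirror.

**Lemma 6.9.** *Let $1\le r_0\le n_0/3$ and $n_0\le N/4$, and suppose that $\tau(n_0e_1)\le1/2$. Then there are $n\in[n_0,n_0+r_0]$ and a set $\Omega$ with $0\in\Omega\subseteq\{n-N/2<x_1<n\}$ such that*
$$\varphi(\Omega)\lesssim\frac{t(n_0-2r_0)}{r_0}+\chi\big(r_0^{-5/2}+L^{2-d}\big)+\max_n\sum_it(i)\,\tau^\circ(r_n(i)-1).$$
*The maximum is over $n\in[n_0,n_0+r_0]$, and the sum is over $n-N/2<i<n$.*

**Proof:** Take the random set $\Omega$ of Section 6.2, with $0\in\mathbb H$. By switching, $\mathbf P(0\notin\Omega)=\tau(0,\theta0)\le1/2$. Conditioning on the folded cluster of $0$ gives
$$\mathbf E\big[\tau^\Omega(0,a)\mathbf 1_{b\notin\Omega}\big]=\sum_K\tilde\pi^{0a}(K)\,\tau_{K\cup\theta K}(b,\theta b)\le\tau^\theta(0,a)\,\tau(b,\theta b).$$
By Lemma 6.8, the conditional mean of $\varphi(\Omega)$ given $0\in\Omega$ is at most
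$$C\sum_i\big(t(i)-t(2n-i)\big)\Big(r_n(i)^{-5/2}+L^{2-d}+\tau^\circ(r_n(i)-1)\Big).$$

Now average over $n$. For $r_n(i)=r\le r_0$, the differences telescope, and their average is $O(r\,t(n_0-2r_0)/r_0)$. Since $\sum_rr^{-3/2}<\infty$, these terms give the first part of the bound. In all other terms, bound the difference by $t(i)$. ∎

**Corollary 6.10.** *There is $c>0$ such that $\sum_x|x_1|^4\tau(x)\lesssim\chi^3$ whenever $\chi\le c\ell^2$.*

**Proof:** The bound $\hat\tau\le\min(\chi,C|p|^{-2})$ gives $t(0)\lesssim\sqrt\chi$ and $\sum_j\tau^\circ(j)\lesssim\sqrt\chi/\ell^2$. By monotonicity, $t(j)\le\chi/j$.

Apply Lemma 6.9 with $n_0=3r_0$ and $r_0=\lceil C\sqrt\chi\rceil$. It gives $\varphi(\Omega)\lesssim\chi/r_0^2+\chi/\ell^2$. So $\varphi(\Omega)\le1/2$ if $C$ is large and $c$ is small.

By (2.12) and monotonicity, $t(j)\le\frac12t(j-2n_0)$ for $2n_0<j\le N/4$. Thus $t$ decays exponentially on the scale $n_0\asymp\sqrt\chi$, and the claim follows. ∎

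### 6.7. Proof of Theorem 4.1

Fix $j$ and consider $\beta=\beta_L^{(j)}+s/(c_*\ell^2)$ for $s\le0$. The three conditions of Section 3 hold:

- Condition 3.1 follows from (2.2) and (6.4).
- Condition 3.2 is Proposition 6.6.
- Condition 3.3 follows from Lemma 6.7 and Corollary 6.10.

The constant $C_1$ depends only on $d$.

Apply Theorem 3.4 for every $j$ along a diagonal subsequence. We may also assume that $s_j=\lim c_*\ell^2(\beta_L^{(j)}-\beta_L^{(1)})$ exists. The limiting families agree where they overlap, and each is obtained by tilting any one of its members. So the limit at $\beta_L^{(1)}+s/(c_*\ell^2)$ is $\nu_{D,\lambda,a+s}$ for all $s\le s_j$.

At $s=s_j$, the limiting variance of $\phi(1)$ is $jR^k$. Under $\nu_{D,\lambda,a+s}$, this variance is locally bounded in $s$. Hence $s_j\to\infty$, and the convergence holds locally uniformly on $\mathbb R$.

The possible triples $(D,\lambda,a)$ lie in a fixed compact set, and every subsequence has a further subsequence as above. We may therefore choose triples $(D_L,\lambda_L,a_L)$ in that set so that the distance to $\nu_{D_L,\lambda_L,a_L+s}$ tends to zero along the full sequence, locally uniformly in $s$. Set $\beta_L=\beta_L^{(1)}-a_L/(c_*\ell^2)$. By (6.4), this completes the case $k=2$.

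For $k=1$, (6.4) gives $\beta_L-\beta_c=O(\ell^{-2})$. Along a subsequence, the limit at $\beta_c+s/(c_*\ell^2)$ is then $\nu_{D,\lambda,a+s}$ for some $a$. It remains to show that $a=0$.

Let $\Gamma_s$ be the covariance of this limit. Integration by parts in the constant direction gives
$$1=-2(a+s)\hat\Gamma_s(0)+4\lambda\,\mathbb E\Big[\phi(0)^3\int\phi\Big].$$
By (2.1), the last expectation lies between $0$ and $3\Gamma_s(0)\hat\Gamma_s(0)$. As $s\to-\infty$, we have $\Gamma_s(0)\lesssim\sum_p(|s|+p^2)^{-1}\to0$. So
$$1/\hat\Gamma_s(0)=2|s|-2a+o(1).$$
On the other hand, Lemma 6.1(b), (6.3) and the convergence of $(\beta_c-\beta)\chi^{\mathbb Z}$ give
$$1/\hat\Gamma_s(0)=c|s|+O(|s|^{-1/2})$$
for some constant $c$. Comparing the two expansions gives $a=0$. ∎

### 6.8. Proof of Theorem 4.2

Take $k=1$, a large $R$, and $\beta=\beta_c+s/(c_*\ell^2)$ with $s$ bounded. Pass to a subsequence along which $(D_L,\lambda_L,s)$ converges. Let $\mathsf H$ be the limiting operator of Section 2.2, and let $G$ be its spectral gap. The constants below do not depend on $R$.

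The limiting covariance is
$$\Gamma(x)=\frac{\operatorname{Tr}\big(e^{-(R-x)\mathsf H}\,y\,e^{-x\mathsf H}\,y\big)}{\operatorname{Tr}e^{-R\mathsf H}}\asymp e^{-Gx},\qquad0\le x\le R/2 .$$
The estimate holds because the ground state is even, while $y$ has a nonzero matrix element between the two lowest states. Since $t$ is monotone and $t(0)\lesssim\ell$, Theorem 4.1 gives, for large $L$,
$$t(j)\lesssim\ell e^{-G|j|/\ell}\quad(|j|\le N/2),\qquad t(N/2-\lceil\ell\rceil)\gtrsim\ell e^{-GR/2}.\tag{6.9}$$

*Upper bound on $\xi_L$.* Apply Lemma 6.9 with $n_0=\lfloor N/4\rfloor$ and $r_0=\lceil\ell\rceil$. Here $\tau^\circ=t/\ell^3$ and $\chi L^{2-d}\to0$. Also $|i|+r_n(i)\ge N/4-O(\ell)$. By (6.9), there is a set $\Omega\subseteq\{|x_1|\le N/4+O(\ell)\}$ with
$$\varphi(\Omega)\lesssim Re^{-GR/4}.$$
This set embeds in the infinite cylinder and in every longer torus. Iterating (2.12) gives exponential decay on all of these graphs, uniformly in their length. It also gives
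$$\liminf_L\ell/\xi_L\ge G-O(R^{-1}\log R).\tag{6.10}$$

*Lower bound on $\xi_L$.* Let $t^\infty$ be the analogue of $t$ on the infinite cylinder. The transfer matrix is positive definite, so
$$t^\infty(j)=\int e^{-E|j|}\,\varrho(dE)$$
for a positive measure $\varrho$ supported on $[1/\xi_L,\infty)$. The infrared bound at $p=\pi e_1$ reads $\int\tanh(E/2)\,\varrho(dE)\lesssim1$. With (6.10), this gives $t^\infty(j)\lesssim\ell e^{-|j|/\xi_L}$.

Now use Lemma 6.1(a), doubling the long side repeatedly. The uniform decay allows us to pass to the limit, so $t(j)\le\sum_{u\in\mathbb Z}t^\infty(j+Nu)$. Together with (6.9), this yields
$$\limsup_L\ell/\xi_L\le G+O(R^{-1}).$$

*Conclusion.* The bounds on $D_L$ and $\lambda_L$ do not depend on $R$, so we may let $R\to\infty$ slowly with $L$. We obtain sequences $D_L,\lambda_L\asymp1$ such that $\ell/\xi_L(\beta_c+s/(c_*\ell^2))$ differs from the gap of $\mathsf H_{D_L,\lambda_L,s}$ by $o(1)$, locally uniformly in $s$.

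Substitute $y=(D\lambda)^{-1/6}z$, and put $E=\lambda^{1/3}D^{-2/3}$. Then
$$\mathsf H_{D,\lambda,s}=E\Big(-\frac12\frac{d^2}{dz^2}+z^4-sD^{1/3}\lambda^{-2/3}z^2\Big).$$
The theorem follows with
$$l_L=\ell D_L^{2/3}\lambda_L^{-1/3},\qquad w_L=\frac{\lambda_L^{2/3}D_L^{-1/3}}{c_*\ell^2}.\qquad∎$$

## 7. Discussion

We expect $D_L$ and $\lambda_L$ to converge. The proof identifies them as barely subcritical limits of $\sum_xx_1^2\tau(x)/(2\chi^2)$ and $-\sum_{a,b,c}U_4(0,a,b,c)/(24\chi^4)$. Their convergence is therefore a question about the blobs alone.

For $k=2$, we expect $\beta_L-\beta_c$ to be asymptotic to a positive multiple of $L^{2-d}\log L$, reflecting Wick ordering. We have proved only the upper bound. We have also not treated the infinite slab.

For $k=3$, the predicted limit is $\Phi^4_3$. Section 5 does not extend to that case: the expansion of Lemma 5.1 is no longer accurate enough, and the limit is not absolutely continuous with respect to a Gaussian measure.

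For $d=4$, the function $\tau_c$ is not square-summable, so the proof of Lemma 6.5 fails. One expects $c_*$ to be replaced by a factor that decays logarithmically in $L$.
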